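\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[A sharp existence theorem for flows by powers of Gauss curvature]{A sharp existence theorem for complete convex hypersurfaces moving by powers of Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

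Let $n\ge1$ and $\alpha>0$. By a \emph{convex hypersurface} we mean the boundary $\Sigma=\partial\cK$ of a closed convex set $\cK\subsetneq\R^{n+1}$ with non-empty interior. It may be closed or non-compact. A smooth one is called \emph{strictly convex} if its principal curvatures are positive. A \emph{smooth solution} of the $\alpha$-Gauss curvature flow with initial data $\Sigma_0=\partial\cK_0$ is a smooth family of strictly convex hypersurfaces $\Sigma_t=\partial\cK_t$, $0<t<T$, such that $\bigcup_{t>0}\cK_t$ has closure $\cK_0$ and
\begin{equation}\label{flow}
\partial_tF=K^\alpha\,\vec n .
\end{equation}
Here $F$ is the position, $K$ the Gauss curvature and $\vec n$ the inner unit normal. For a graph $x_{n+1}=u(x,t)$ the equation reads
\begin{equation}\label{graph}
u_t=(1+|Du|^2)^{\frac{1-(n+2)\alpha}2}(\det D^2u)^\alpha .
\end{equation}
In this paper we determine exactly which $\Sigma_0$ admit a smooth solution.

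The flow goes back to Firey \cite{F}. Smooth closed strictly convex hypersurfaces shrink smoothly to points, by the work of Tso \cite{T} and Chow \cite{C85}. Andrews \cite{A} showed that for $\alpha\le1/n$ every closed convex hypersurface becomes smooth and strictly convex at once. For $\alpha>1/n$ flat sides persist for some time \cite{H,A}. For $\alpha=1$ and smooth data, Chopp, Evans and Ishii \cite{CEI} found that a point waits before moving if two of its principal curvatures vanish, and does not wait if at most one does. Daskalopoulos and Savin \cite{DS} gave sufficient conditions for instantaneous motion in terms of volumes of sections, and showed that edges move at once exactly when $(n-2)\alpha\le1$. They also proved strict convexity and $C^{1,\beta}$ regularity at points which have moved.

In the non-compact case, Choi, Daskalopoulos, Kim and Lee \cite[Theorem 1.1]{CDKL} proved that every \emph{locally uniformly convex} $\Sigma_0$ admits a smooth solution for all time, which stays a graph over a fixed domain. Their theorem was extended to other speeds in \cite{LL,PW}. B.~Choi, K.~Choi and Daskalopoulos \cite{CCD} considered weakly convex data lying in a cylinder of bounded cross section. They obtained a unique viscosity solution and, in their study of convergence to translators, smoothness over compact subdomains at large times.

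Our main result replaces local uniform convexity by a condition which is necessary and sufficient, for all $n$ and $\alpha$. It also gives uniqueness with no assumption at infinity.

\begin{theorem}\label{main}
A convex hypersurface $\Sigma_0\subset\R^{n+1}$ is the initial data of a smooth solution of \eqref{flow} if and only if it contains no line and one of the following holds:
\begin{enumerate}
\item[(a)] $\alpha\le1/n$;
\item[(b)] $\alpha>1/n$, and $W(X)=\infty$ for every $X\in\Sigma_0$, where $W$ is defined below.
\end{enumerate}
The solution is unique. If $\Sigma_0$ is non-compact, it exists for $0<t<\infty$, and $\operatorname{dist}(Y,\Sigma_0)\to0$ as $Y\to\infty$ in $\Sigma_t$.

Suppose in addition that $\Sigma_0$ is the graph of a function $u_0$ on a convex open set $\Omega\subset\R^n$, and that $u_0\to+\infty$ at $\partial\Omega$ and at infinity. Then $\Sigma_t$ is the graph of a smooth solution $u$ of \eqref{graph} on $\Omega\times(0,\infty)$, and $u(\cdot,t)\to u_0$ as $t\to0$.
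\end{theorem}

\begin{definition}[The Wiener quantity]\label{defW}
Let $q=1/\alpha<n$ and $X\in\Sigma_0$. Choose orthonormal coordinates in which $e_{n+1}$ points from $X$ into $\inte\cK_0$, and put $u_0(y)=\inf\{z:(y,z)\in\cK_0\}$. Write $X=(x,u_0(x))$, and fix $r>0$ such that $u_0$ is finite near $\overline{B_r(x)}$. For integers $j\ge0$ let $h_j=2^{-j}$ and
\[
D_j=\{y:\ |y|\le r,\ u_0(x+y)+u_0(x-y)-2u_0(x)\le h_j\},\qquad \delta_j=\frac{h_j^{\,n-q}}{|D_j|^2}.
\]
A finite or infinite interval $I$ of non-negative integers is \emph{$k$-flat} if there is a $k$-dimensional subspace $E$ such that
\[
D_{\min I}\cap E\subset 3^nD_j\qquad\text{for all }j\in I.
\]
For a countable family $z=(z_i)$ of positive numbers, set
\[
\|z\|_\gamma=\begin{cases}
\big(\sum_i z_i^{1/\gamma}\big)^\gamma,&\gamma>0,\\
\sup_{G\text{ finite}}\ \log_2(1+\#G)\,\min_{i\in G}z_i,&\gamma=0,\\
\sup_i z_i,&\gamma<0.
\end{cases}
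\]
Put $W_n(I)=\sup_{j\in I}\delta_j$, and for $k=n-1,\dots,1$ put
\[
W_k(I)=\sup\big\|\big(W_{k+1}(J_i)\big)_i\big\|_{k+1-q},
\]
where the supremum is over families of disjoint $(k+1)$-flat intervals $J_i\subset I$. Finally,
\[
W(X)=\sup\{W_1(I): I\text{ is $1$-flat}\}.
\]
\end{definition}

Every $\Sigma_0$ has a \emph{generalized solution}, obtained by approximation from inside (Section \ref{sec:pre}). We say that $X\in\Sigma_0$ \emph{waits} if it lies on the generalized solution at some positive time. Theorem \ref{main} follows from a pointwise statement, which also shows that the finiteness of $W(X)$ does not depend on the choices made above.

\begin{theorem}\label{point}
Suppose that $\Sigma_0$ contains no line, and let $\Sigma_t$ be its generalized solution. Then $\Sigma_t$ is smooth and strictly convex and satisfies \eqref{flow} at each point of $\Sigma_t\setminus\Sigma_0$. A point $X\in\Sigma_0$ waits if and only if $\alpha>1/n$ and $W(X)<\infty$.
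\end{theorem}

The following consequence involves only the Gauss curvature of $\Sigma_0$, which exists almost everywhere by Alexandrov's theorem.

\begin{corollary}\label{cor}
Let $\alpha>1/n$. If $K^{-(n\alpha-1)/2}\in L^1_{\rm loc}(\Sigma_0)$, then $\Sigma_0$ admits a smooth solution. This is false for every smaller exponent in place of $(n\alpha-1)/2$.
\end{corollary}

\begin{remark}[Computing $W$]
Single indices are $n$-flat, and $\|z\|_\gamma\le C\|z\|_{n-q}$ for $\gamma\le n-q$. Hence
\begin{equation}\label{rough}
\sup_j\delta_j\le W\le C\Big(\sum_j\delta_j^{1/(n-q)}\Big)^{n-q}.
\end{equation}
For locally uniformly convex data $\delta_j\ge ch_j^{-q}$, so Theorem \ref{main} contains the theorem of \cite{CDKL}. For $n=1$ we have $W=\sup_j\delta_j$. For $n=2$, the quantity $W$ is finite exactly when the sums $\sum_{j\in I}h_j|D_j|^{-2\alpha/(2\alpha-1)}$ over $1$-flat intervals $I$ are bounded. For instance, let $n=2$, $\alpha=1$, and $u_0=g(x_2)\ge0$ near the origin, with $g$ even and $g(0)=0$. Then the origin waits if and only if $\int_0g(s)s^{-3}\,ds<\infty$.
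\end{remark}

\begin{remark}[Volumes alone do not decide]
Let $q<n$ and $0\le k\le n$. Suppose that $u_0=\sum_{i>k}|x_i|^{m_i}$ near $0$, with $m_i\ge1$, and put $s=2\sum1/m_i$. Then $\delta_j$ is comparable to $h_j^{n-q-s}$, so \eqref{rough} settles the cases $s\ne n-q$. If $s=n-q$, then every interval is $k$-flat, while $(k+1)$-flat intervals have bounded length. Therefore the origin waits exactly when
\[
s<n-q,\qquad\text{or}\qquad s=n-q\ \text{ and }\ (k=0\ \text{ or }\ k+1<q).
\]
The case $u_0=|x_n|$ recovers the threshold of \cite{DS}.
\end{remark}

\noindent\emph{Discussion of the proof.} The estimates of \cite{CDKL} propagate an initial lower bound for the principal curvatures. No such bound is available here, and we work with the Legendre transform $v$ instead. As in \cite{A,CCD}, Chow's Harnack inequality controls the speed. At a point which has moved, it gives two-sided bounds for $\det D^2v$, and Pogorelov's method then gives smoothness.

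The main work is the characterization of waiting points. The sets $D_j$ may degenerate and rotate arbitrarily, so we organize the scales into a tree of flat intervals. When $W<\infty$, we attach to each branch an explicit convex function whose Hessian determinant is bounded below by a telescoping product. These functions are glued into a barrier. Conversely, at a waiting point the Harnack inequality gives $\det D^2v\ge cv^{-q}$. We select nested flat intervals along which the sublevel sets of the solution shrink slowly on average, and integrate this inequality over a set of slopes adapted to them. The two arguments give the same quantity $W$, including the logarithm which appears for $\alpha=\frac12,\dots,\frac1{n-1}$.

\smallskip
Section \ref{sec:pre} introduces the generalized solution and describes it near infinity. Section \ref{sec:curv} contains the curvature estimates. Sections \ref{sec:bar} and \ref{sec:sep} prove the two halves of the waiting criterion, and with Section \ref{sec:curv} they prove Theorem \ref{point}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:ex}.

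\subsection{Notation}
\begin{enumerate}
\item We write $q=1/\alpha$ and $\gamma_k=k+1-q$.
\item The support function of a set $A$ is $S_A(\nu)=\sup_{Y\in A}\nu\cdot Y$.
\item A \emph{recession direction} of $\cK_0$ is a unit vector $e$ with $\cK_0+e\subset\cK_0$. The function $S_{\cK_0}$ is finite on the open cone $\Gamma$ of vectors $\nu$ with $\nu\cdot e<0$ for all such $e$. If $\cK_0$ contains no line, then $\Gamma$ is dense in $\{S_{\cK_0}<\infty\}$.
\item When $X\in\Sigma_0$ is fixed, we use coordinates as in Definition \ref{defW}, with $X=0$. We choose $p_0\in\partial u_0(0)$ and put $f(y)=u_0(y)-p_0\cdot y\ge0$. Thus $f\le h_j$ on $D_j$.
\end{enumerate}

\section{Preliminaries}\label{sec:pre}

Choose an increasing sequence of compact convex bodies $\cK^i_0$, with smooth strictly convex boundaries, whose union is $\inte\cK_0$. By \cite{T,C85} each has a smooth flow $\cK^i_t$, which shrinks to a point at a time $T_i$. These flows increase with $i$. The \emph{generalized solution} is $\Sigma_t=\partial\cK_t$, where
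\[
\cK_t=\overline{\textstyle\bigcup_i\cK^i_t},\qquad 0\le t<T_*:=\sup_iT_i.
\]
A compact subset of $\inte\cK_t$ lies in $\inte\cK^i_t$ for large $i$. A compact subset of $\inte\cK_0$ lies in $\inte\cK_t$ for small $t$.

Let $S(\nu,t)$ be the support function of $\cK^i_t$. Then $v(p,t)=S((p,-1),t)$ is the Legendre transform of its lower boundary. It is smooth on $\R^n$, has positive Hessian, and satisfies
\begin{equation}\label{dual}
-v_t=b(p)(\det D^2v)^{-\alpha},\qquad b(p)=(1+|p|^2)^{\frac{1-(n+2)\alpha}2}.
\end{equation}
Put $\theta=1/(1+n\alpha)$. Chow's Harnack inequality \cite{C91} states that, on a smooth closed strictly convex solution, $t^{1-\theta}K^\alpha$ is non-decreasing in $t$ at each fixed normal. By integration, for $0<t<t'<T_i$,
\begin{equation}\label{harnack}
\frac\theta t\big(S(\nu,0)-S(\nu,t)\big)\le-S_t(\nu,t)\le\frac{\theta t^{\theta-1}}{t'^\theta-t^\theta}\big(S(\nu,t)-S(\nu,t')\big).
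\end{equation}
If the origin is in $\inte\cK_{t'}$, the upper bound gives $e^{-C(t-s)}\cK_s\subset\cK_t\subset\cK_s$ for $s<t$ in a compact subinterval of $(0,t')$. So $\cK_t$ depends continuously on $t$.

\begin{proposition}[Behavior at infinity]\label{inf}
If $\cK_0$ is non-compact, then $T_*=\infty$, and for all $r,T>0$ there is $R$ such that
\[
B_r(Y)\subset\cK_0\ \text{ and }\ |Y|\ge R\qquad\Longrightarrow\qquad Y\in\inte\cK_T .
\]
If $\cK_0$ contains a line, then $\cK_t=\cK_0$ for all $t$.
\end{proposition}

\begin{proof}
We claim that there is $L=L(r,T)$ with the following property. If $\cK_0$ contains the $r$-neighborhood of a segment of length $2L$ and midpoint $Y$, then $T<T_*$ and $Y\in\inte\cK_T$.

Take $Y=0$ and $s=r/3$. Let $A$ be the ellipsoid with semi-axis $L$ along the segment and all other semi-axes equal to $s$. The product of its principal radii is $(s^nL)^2S_A^{-n-2}$. Hence the body $A+\overline{B_s}\subset\inte\cK_0$, whose support function on the unit sphere is $S=S_A+s$, satisfies
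\[
K\le\min\{s^{-n},\ (s^nL)^{-2}S^{n+2}\}.
\]
Let $\eps=2^{-n\alpha-1}/T$. Where $S\ge s^{-n\alpha}/\eps$, the first bound gives $K^\alpha\le\eps S$. Elsewhere the second bound gives the same inequality, once $L$ is large. Thus the bodies $(1-\frac t{2T})(A+\overline{B_s})$, $0\le t\le T$, shrink at least as fast as the flow. By comparison they lie in $\cK^i_t$ for large $i$, which proves the claim.

If $\cK_0$ contains a line, the claim applies to each of its interior points. For the first assertion, assume $0\in\cK_0$, and let $B_r(Y_i)\subset\cK_0$ with $|Y_i|\to\infty$. Along a subsequence, $Y_i/|Y_i|$ tends to a recession direction $e$. Let $L=L(r/2,T)$. For large $i$, the set $\cK_0$ contains $B_r(Y_i+Le)$ and
\[
(1-L/|Y_i|)\,B_r(Y_i)\supset B_{r/2}(Y_i-Le).
\]
So $Y_i\in\inte\cK_T$ by the claim, and no sequence of counterexamples exists.
\end{proof}

In particular, if $e$ is a recession direction, $Y\in\inte\cK_0$ and $t>0$, then
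\begin{equation}\label{ray}
Y+se\in\inte\cK_t\qquad\text{for all large }s.
\end{equation}

\section{Curvature estimates}\label{sec:curv}

The estimate of this section needs no information about the initial curvature. The computation is Pogorelov's; see \cite{GH} for a parabolic version.

\begin{theorem}[Regularity away from $\Sigma_0$]\label{reg}
Let $0<t_0<T_*$ and $X\in\Sigma_{t_0}\setminus\Sigma_0$. Near $(X,t_0)$, the family $\Sigma_t$ is smooth and strictly convex and satisfies \eqref{flow}.
\end{theorem}

\begin{proof}
Take $X=0$, with $e_{n+1}$ pointing into $\inte\cK_{t_0}$. Let $v^i(p,t)$ and $v(p,t)$ be the support functions of $\cK^i_t$ and $\cK_t$ at $(p,-1)$. Then $v(\cdot,t_0)\ge0$. Its zero set $Z$ consists of the slopes of the supporting hyperplanes at $X$, and is non-empty, compact and convex.

Let $p\in Z$ and $\nu=(p,-1)$. Since $0\in\inte\cK_0$, there is $Y\in\inte\cK_0$ with $\nu\cdot Y>0$. Hence $v(p,0)>0$. Moreover \eqref{ray} forces $\nu\cdot e<0$ for each recession direction $e$. So $v(\cdot,0)$ is finite near $Z$, and there $v^i(\cdot,t)\to v(\cdot,t)$ uniformly for each $t<T_*$.

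The upper bound in \eqref{harnack} now bounds $-v^i_t$ near $Z\times\{t_0\}$. Consequently $v^i(p,0)-v^i(p,t)\ge c$ on a smaller neighborhood, and the lower bound in \eqref{harnack} applies. We obtain a bounded convex neighborhood $U$ of $Z$ and $\tau>0$ such that, for large $i$,
\begin{equation}\label{two}
c\le-v^i_t\le C,\quad c\le\det D^2v^i\le C,\quad|Dv^i|\le C\qquad\text{on }\overline U\times[t_0-\tau,t_0+\tau].
\end{equation}
We have $v(\cdot,t_0)>0$ on $\partial U$ and $v(\cdot,t_0-\tau)\ge c\tau$ on $U$. So there are $\eta>0$ and $\tau'\in(0,\tau)$ such that, for large $i$, $v^i>\eta$ on the parabolic boundary of $Q=U\times(t_0-\tau,t_0+\tau']$.

Drop the index $i$, and write \eqref{dual} as $q\log(-v_t)+\log\det D^2v=g(p)$. The linearized operator is $\cL\phi=q\phi_t/v_t+v^{kl}\phi_{kl}$. Fix a unit vector, denote differentiation along it by the index $1$, and consider a maximum point of
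\[
w=\log(\eta-v)+\log v_{11}+\tfrac12v_1^2\qquad\text{in }Q\cap\{v<\eta\}.
\]
There $\cL w\le0$, because $v_t<0$. Complete the vector to a basis, not necessarily orthonormal, in which $D^2v$ is diagonal at this point. We have $\cL v=n+q$ and $\cL v_1=g_1$, and
\[
\cL v_{11}=g_{11}+q\frac{v_{1t}^2}{v_t^2}+\sum_{k,l}\frac{v_{1kl}^2}{v_{kk}v_{ll}},\qquad\text{so}\qquad
\cL\log v_{11}\ge\frac{g_{11}}{v_{11}}+\sum_{k>1}\frac{v_{11k}^2}{v_{11}^2v_{kk}} .
\]
For $k>1$, the condition $w_k=0$ reads $v_{11k}/v_{11}=v_k/(\eta-v)$. The last sum therefore cancels the terms with $k>1$ in
\[
\cL\log(\eta-v)=-\frac{n+q}{\eta-v}-\sum_k\frac{v_k^2}{v_{kk}(\eta-v)^2},
\]
and we are left with
\[
0\ge v_{11}+v_1g_1+\frac{g_{11}}{v_{11}}-\frac{n+q}{\eta-v}-\frac{v_1^2}{v_{11}(\eta-v)^2}.
\]
Thus $(\eta-v)v_{11}\le C$ at the maximum point, and hence on all of $Q$.

With \eqref{two}, this gives $cI\le D^2v^i\le CI$ on a fixed neighborhood of $Z\times\{t_0\}$. There \eqref{dual} is uniformly parabolic. It is also concave, since $-(\det M)^{-\alpha}$ is a concave function of $M>0$. The Evans--Krylov and Schauder estimates \cite{K} bound all derivatives of $v^i$. So the limit $v$ is a smooth solution with $D^2v>0$ near $Z\times\{t_0\}$. Its Legendre transform represents $\Sigma_t$ near $(X,t_0)$, and the theorem follows.
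\end{proof}

\section{Barriers at waiting points}\label{sec:bar}

In this section $q<n$. We first construct the function attached to a single branch. For $0<w\le1$ put
\[
\Phi_k(w)=\int_0^1(w+s)^{-1-\gamma_k}\,ds .
\]
Each point of $[w,1+w]$ lies in a subinterval of the form $[a,2a]$. Therefore
\begin{equation}\label{Phi}
(w+s)^{-\gamma_k}\le C\,\Phi_k(w)\qquad(0\le s\le1).
\end{equation}
Given weights $w_2,\dots,w_n\in(0,1]$, define $\varphi_k$ for $1\le k<n$ by
\[
\varphi_k(0)=\varphi_k'(0)=0,\qquad\varphi_k''(s)=(w_{k+1}+s)^{-1-\gamma_k}/\Phi_k(w_{k+1}).
\]
For $\omega\in\R^n$ let
\[
A_k=(\omega_k^2+\dots+\omega_n^2)^{1/2},\qquad R_1=A_1,\qquad R_{k+1}=w_{k+1}R_k+A_{k+1},
\]
and define
\[
\Psi(\omega)=n\sum_{k=1}^nA_k+\sum_{k=1}^{n-1}R_k\,\varphi_k\Big(\frac{A_{k+1}}{R_k}\Big).
\]
Here $A_{k+1}\le R_k$, and a term with $R_k=0$ is taken to be zero.

\begin{proposition}\label{model}
The following hold, with constants depending only on $n$ and $\alpha$.
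\begin{enumerate}
\item[(a)] $\Psi-|\omega_n|$ is convex, even and homogeneous of degree one, and $A_1\le\Psi\le CA_1$.
\item[(b)] Let $\omega'=(\omega_1,\dots,\omega_{k-1},0,\dots,0)$. Then $\Psi(\omega')$ does not depend on the weights $w_l$ with $l\ge k$, and $0\le\Psi(\omega)-\Psi(\omega')\le CA_k$.
\item[(c)] If $\omega_n\ne0$, then $\Psi$ is smooth near $\omega$, and every symmetric matrix $Q\ge D^2\Psi(\omega)$ satisfies
\[
\det Q\ \ge\ \frac{c\,Q(\omega,\omega)}{A_1^{\,q}\,R_n^{\,n+1-q}\,\prod_{k<n}\Phi_k(w_{k+1})}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The function $R\varphi_k(A/R)$ is convex on $\{0\le A\le R\}$. Its $A$-derivative lies in $[0,1]$ and its $R$-derivative in $[-1,0]$. Each $R_k$ is a linear combination of $A_1,\dots,A_k$ with coefficients in $[0,1]$. So $\Psi$ is a convex function of $(A_1,\dots,A_n)$ on the cone $A_1\ge\dots\ge A_n\ge0$, with partial derivatives in $[1,n+1]$. This gives (a) and (b).

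For (c), the chain rule gives
\begin{equation}\label{hess}
D^2\Psi\ge\sum_{k<n}D^2A_k+\sum_{k<n}m_k\Big(DA_{k+1}-\frac{A_{k+1}}{R_k}DR_k\Big)^{\otimes2},
\end{equation}
where, by \eqref{Phi},
\[
m_k=\frac{R_k^{\gamma_k}}{R_{k+1}^{\gamma_{k+1}}\,\Phi_k(w_{k+1})}\le\frac C{R_{k+1}}\le\frac C{A_{k+1}} .
\]
Let $c_k=\omega_k/A_k$ and $s_k=A_{k+1}/A_k$, so that $DA_k=c_ke_k+s_kDA_{k+1}$. Put $\tau_k=-s_ke_k+c_kDA_{k+1}$. Then $DA_1,\tau_1,\dots,\tau_{n-1}$ is an orthonormal basis, and
\[
DA_{k+1}=s_kDA_k+c_k\tau_k,\qquad D^2A_k\ge A_k^{-1}\tau_k^{\otimes2}.
\]
In particular, the vector in parentheses in \eqref{hess} is $c_k\tau_k$ plus a combination of $DA_1,\tau_1,\dots,\tau_{k-1}$.

For each $k$ we keep one rank-one term in \eqref{hess}. If $c_k^2\ge\frac12$, we keep the $k$-th term of the second sum. Otherwise $A_k\le\sqrt2A_{k+1}$, and we keep $A_k^{-1}\tau_k^{\otimes2}\ge cm_k\tau_k^{\otimes2}$. The retained vectors form a triangular system. Hence
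\[
\det\big(D^2\Psi+DA_1^{\otimes2}\big)\ge c\prod_{k<n}m_k=\frac{c\,A_1^{2-q}}{R_n^{n+1-q}\prod_{k<n}\Phi_k(w_{k+1})}.
\]
Since $D^2\Psi\,\omega=0$, the quantity $\det(D^2\Psi+\ell^{\otimes2})$ is a constant multiple of $(\ell\cdot\omega)^2$ as a function of the vector $\ell$. Also $DA_1\cdot\omega=A_1$. We may assume $Q(\omega,\omega)>0$. The vector $\ell=Q\omega/\sqrt{Q(\omega,\omega)}$ satisfies $Q\ge\ell^{\otimes2}$, so $2Q\ge D^2\Psi+\ell^{\otimes2}$. This proves (c).
\end{proof}

\begin{theorem}\label{suff}
If $\alpha>1/n$ and $W(X)<\infty$, then $X$ waits.
\end{theorem}

\begin{proof}
The constants $c,C$ in this proof depend only on $n$, $\alpha$ and $W(X)$.

\step{Step 1: The tree.} Given an interval $I$ and a subspace $V\ne\{0\}$, split $I$ into consecutive intervals as follows. An interval $J$ starting at $a=a(J)$ ends just before the first $j\in I$ with $D_j\cap V\subset\frac12D_a$. If there is no such $j$, it runs to the end of $I$. By compactness, there is $x_J\in V\cap\bigcap_{j\in J}D_j$ outside the interior of $\frac12D_a$. Choose $\xi_J$ with
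\[
|\xi_J\cdot y|\le1\ \text{ on }D_a,\qquad\xi_J\cdot x_J\ge\tfrac12,
\]
and let $N_J$ be the support function of $D_a\cap V$.

The \emph{nodes} of level $1$ are obtained by splitting $\{0,1,2,\dots\}$ with $V=\R^n$. The \emph{children} of a node $J$ of level $k<n$ are obtained by splitting $J$ with the subspace $V\cap\xi_J^\perp$, and have level $k+1$. Each index $j$ determines a \emph{branch} $J_1\supset\dots\supset J_n\ni j$, with vectors $x_k=x_{J_k}$ and $\xi_k=\xi_{J_k}$.

We have $\xi_l\cdot x_m=0$ for $m>l$, and $|\xi_l\cdot x_m|\le1$ for all $l,m$. If $y=\sum_{l\le k}c_lx_l\in D_{a(J_k)}$, it follows that $|c_l|\le2(1+\sum_{m<l}|c_m|)$. Hence $\sum|c_l|\le3^n$. So $J_k$ is $k$-flat, and
\begin{equation}\label{frame}
D_{a(J_n)}\subset3^n\operatorname{conv}\{\pm x_1,\dots,\pm x_n\}.
\end{equation}

The function $N_J$ decreases at least by the factor $\frac12$ from one sibling to the next, and does not increase from a parent to a child. So the sum of the $N_{J'}$ over $J$ and its descendants is at most $CN_J$. A node with $a(J)>j$ is a later sibling of a node on the branch of $j$, or a descendant of such a sibling. Therefore
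\begin{equation}\label{future}
\sum_{a(J)>j}N_J\le CS_{D_j}.
\end{equation}

\step{Step 2: The weights.} Let $I$ be a node of level $k<n$, and put $z_J=W_{k+1}(J)$ for its children $J$. Then $\|z\|_{\gamma_k}\le W_k(I)<\infty$. There are positive weights $w_J$ with
\[
\sum_Jw_J\le1,\qquad\Phi_k(w_J)\,z_J\le CW_k(I).
\]
Indeed, if $\gamma_k>0$, take $w_J=(z_J/W_k(I))^{1/\gamma_k}$. If $\gamma_k=0$, give the weight $1/(i(i+1))$ to the child with the $i$-th largest $z_J$. If $\gamma_k<0$, then $\Phi_k$ is bounded, and any positive weights with sum at most $1$ will do. Writing $w_k=w_{J_k}$ along a branch, we get
\begin{equation}\label{weights}
\delta_{a(J_n)}\prod_{k<n}\Phi_k(w_{k+1})\le C .
\end{equation}

\step{Step 3: Gluing.} For each $j$, evaluate $\Psi$, $A_k$ and $R_k$ with the weights of the branch of $j$, at the point $\omega_k=p\cdot x_k$. Denote the first of these functions of $p$ by $\Psi_j$. Put
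\[
g_j=\big(h_j/h_{a(J_n)}\big)^{\frac{n-q}{n+1-q}}R_n,\qquad
\sigma_j=\Psi_j+\sum_{i\ge j}g_i+C_*\sum_{a(J)>j}N_J .
\]
We claim that, for $C_*$ large,
\begin{equation}\label{sigma}
\sigma_j-\sigma_{j+1}\ge g_j,\qquad cS_{D_j}\le\sigma_j\le CS_{D_j}.
\end{equation}
If the branches of $j$ and $j+1$ coincide, the first inequality is clear. Otherwise, let $J$ be the node of smallest level with $a(J)=j+1$. Proposition \ref{model}(b) gives $\Psi_{j+1}\le\Psi_j+CN_J$, and the term $C_*N_J$ in $\sigma_j$ compensates for this increase.

The lower bound for $\sigma_j$ follows from \eqref{frame}. For the upper bound, the sum of the $g_i$ over a node of level $n$ is at most
\[
CR_n\le C\sum_{k\le n}w_{k+1}\cdots w_n\,|p\cdot x_k|.
\]
The products $w_{k+1}\cdots w_n$ have sum at most $1$ over the branches through a given node of level $k$. So $\sum_{i\ge j}g_i\le C\sum_J|p\cdot x_J|$, where $J$ runs over the nodes which contain $j$ or start after $j$. Now \eqref{future} completes the proof of \eqref{sigma}.

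Let $\bar\sigma_j=c_*(1+\sqrt{h_j})\,\sigma_j$, with $c_*$ so small that $\bar\sigma_j\le\frac12S_{D_j}$, and let $\bar\sigma_\infty=\lim\bar\sigma_j$. Let $\chi(s)=(1-1/s)_+^3$, with $\chi(0)=0$. For $0\le h\le1$ define
\[
\sigma(p,h)=\bar\sigma_\infty(p)+\sum_{j\ge0}\chi(h/h_j)\,\big(\bar\sigma_j(p)-\bar\sigma_{j+1}(p)\big).
\]
This function is continuous, and it is $C^2$ in $h>0$. For $h>0$, summation by parts writes it as a convex combination
\[
\sigma(\cdot,h)=\sum_j\kappa_j\bar\sigma_j,\qquad\kappa_j=\chi(h/h_j)-\chi(h/(2h_j)).
\]
Here $\kappa_j=0$ unless $h_j<h$. So $\sigma(\cdot,h)$ is the support function of a symmetric compact convex set $\cB_h\subset\overline{B_r}$ on which $f\le h/2$. By continuity this also holds for $h=0$. Since $-s\chi''\le2\chi'$, we have, for $2h_j<h\le4h_j$,
\begin{equation}\label{interp}
\kappa_j\ge c,\qquad h\sigma_h\ge cg_j,\qquad-h\sigma_{hh}\le2\sigma_h,\qquad\sigma(p,h)\ge(1+c\sqrt h)\,\sigma(p,0).
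\end{equation}

\step{Step 4: Comparison.} Let $u^i(\cdot,t)$ be the function describing the lower boundary of $\cK^i_t$, minus $p_0\cdot y$. For small $s>0$, the graph of $u_0+s$ over $\overline{B_r}$ is a compact subset of $\inte\cK_0$. Hence $u^i(\cdot,0)\to f$ uniformly on $\overline{B_r}$. For the same reason there is $t_0>0$ such that, for large $i$, the function $u^i$ is smooth and less than $f+\frac12$ on $\overline{B_r}\times[0,t_0]$.

Let $\lambda(t)=1-Mt$ and $t_1=\min\{t_0,1/(2M)\}$, where $M$ is fixed below. Given $\eps>0$, take $i$ so large that $u=u^i$ satisfies $u(\cdot,0)<f+\eps$ on $\overline{B_r}$. We claim that
\begin{equation}\label{claim}
u(y,t)<h+\eps(1+t)\qquad\text{for }y\in\lambda(t)\cB_h,\quad0\le h\le1,\quad0\le t\le t_1.
\end{equation}
Taking $y=0$, $h=0$ and $\eps\to0$ then gives $X\in\cK_{t_1}$.

Suppose that \eqref{claim} first fails at $(y,h,t)$. Then $t>0$ and $h<1$. Let $v$ be the Legendre transform of $u$, and let $p=Du(y,t)$. The function
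\[
G(p',h',t')=v(p',t')-\lambda(t')\sigma(p',h')+h'+\eps(1+t')
\]
is non-negative for $t'\le t$. It vanishes at $(p,h,t)$, and $p\cdot y=\lambda\sigma(p,h)$.

Assume first that $h=0$. Then $\lambda(\sigma(p,h')-\sigma(p,0))\le h'$ for all $h'$. The last inequality in \eqref{interp} forces $\sigma(p,0)=0$, so $p\cdot y=0$. Since $u(0,t)\le u(y,t)$, strict convexity gives $y=0$. Then $u(y',t)+u(-y',t)-2u(0,t)\le2h'$ on $\lambda\cB_{h'}$. As $D^2u>0$, it follows that $|\cB_{h'}|=O(h'^{\,n/2})$. But $\cB_{4h_j}\supset cD_j$ and $|D_j|^2\ge ch_j^{n-q}$, a contradiction.

Thus $0<h<1$, and $\lambda\sigma_h=1$ at $(p,h)$. Choose $j$ with $2h_j<h\le4h_j$. By \eqref{interp}, $g_j(p)\le Ch$. The Hessian of $(s,h')\mapsto G(sp,h',t)$ at $(1,h)$ is non-negative, so $D^2v(p,p)\,(-\lambda\sigma_{hh})\ge1$. By \eqref{interp} again,
\[
D^2v(p,p)\ge h/2 .
\]
Next, $\lambda\sigma(\cdot,h)$ is the sum of $c\Psi_j$ and a convex function. Up to a constant, the smooth function $v(\cdot,t)$ touches it from above at $p$. By Proposition \ref{model}(a), this requires $p\cdot x_n\ne0$, and then $D^2v\ge cD^2\Psi_j$ at $p$.

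Apply Proposition \ref{model}(c). The change from $\omega$ to $p$ contributes the factor $\det(x_1,\dots,x_n)^2$, which is at least $c|D_{a(J_n)}|^2$ by \eqref{frame}. With \eqref{weights} we obtain
\[
\det D^2v\ge\frac{c\,h\,h_{a(J_n)}^{n-q}}{A_1^qR_n^{n+1-q}}=\frac{c\,h\,h_j^{n-q}}{A_1^q\,g_j^{n+1-q}}\ge\frac c{A_1^q}\ge\frac c{\sigma(p,h)^q}.
\]
Since $b\le1$ for $\alpha>1/n$, equation \eqref{dual} gives $-v_t\le C_1\sigma(p,h)$, with $C_1$ independent of $M$, $\eps$ and $i$. On the other hand $\partial_tG\le0$, that is, $-v_t\ge M\sigma(p,h)+\eps$. The choice $M=C_1$ gives a contradiction.
\end{proof}

\section{Separation from the initial hypersurface}\label{sec:sep}

We now prove the converse of Theorem \ref{suff}. The sections of the initial data need not be balanced about $X$, so we use only one-sided bounds for them.

\begin{theorem}\label{nec}
Suppose that $\Sigma_0$ contains no line and that $X\in\Sigma_0$ waits. Then $\alpha>1/n$ and $W(X)<\infty$.
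\end{theorem}

\begin{proof}
Let $X=0\in\cK_T$. After decreasing $T$, we have $\eps e_{n+1}\in\inte\cK_T$ for all small $\eps>0$. Fix $N$ larger than the norm of every subgradient of $f$ on $\overline{B_r}$. The constants below may depend on $\cK_0$, $X$, $r$, $N$ and $T$. They do not depend on $\eps$ or on the intervals that we choose.

\step{Step 1: An elliptic inequality.} Given $\eps$, choose $i$ with $\eps e_{n+1}\in\inte\cK^i_T$. Let $S$ be the support function of this flow, and put $v(p)=S((p+p_0,-1),T/2)+\eps$. By \eqref{harnack} with $t'=T$, the speed $-S_t((p+p_0,-1),T/2)$ is at most $Cv(p)$. Let $f^*$ be the Legendre transform of $f$. Then \eqref{dual} gives
\begin{equation}\label{ell}
0<v\le f^*+\eps,\qquad\det D^2v\ge c\,v^{-q}\quad\text{for }|p|\le N .
\end{equation}
Since there is no line, $f^*$ is bounded on some closed ball $U$ not containing $0$. As $f^*(0)=0$, we may rescale $U$ so that it lies in $\{|p|\le N\}$, and we have $f^*\le Cs$ on $sU$ for $0<s\le1$.

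Let $U'$ be the concentric ball of half the radius. For $\eps\le s\le1$ we have $0<v\le Cs$ on $sU$, and hence $|Dv|\le C$ on $sU'$. The set $P_\eps=\bigcup_{\eps\le s\le1}sU'$ therefore satisfies
\[
C\ge|Dv(P_\eps)|\ge c\int_{P_\eps}|p|^{-q}\,dp .
\]
Letting $\eps\to0$ shows that $q<n$.

\step{Step 2: Sublevel sets.} By monotone convergence, it suffices to bound $W_1(I_1)$ for finite $1$-flat intervals $I_1=[a_1,b_1]$. Fix one, and take $\eps\le h_{b_1+1}$. Put
\[
\tilde f(y)=\sup_{|p|\le N}\big(p\cdot y-f^*(p)\big),\qquad u(y)=\max_{|p|\le N}\big(p\cdot y-v(p)\big).
\]
Then $\tilde f\ge0$, and $\tilde f=f$ on $\overline{B_r}$. The function $u$ is convex, $N$-Lipschitz and coercive, with $u(0)<0$ and $u\ge\tilde f-\eps$.

Let $Z_j=\{\tilde f\le2h_j\}$. Since $f^*$ is bounded on $U$, the set $Z_0\cap(-Z_0)$ is bounded. By convexity,
\begin{equation}\label{Z}
D_j\subset Z_j\cap(-Z_j)\subset C_0D_j .
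\end{equation}
Let $H_j$ be the support function of $Z_j$, with values in $[0,\infty]$. In this section $\sigma_j$ denotes the support function of $\{u\le h_j\}$. Both are subadditive and non-increasing in $j$, and $0\le\sigma_j\le H_j$ for $j\le b_1+1$.

Let $j\le b_1$ and $\omega\ne0$, and suppose that $\rho h_{j+1}>\sigma_j(\omega)-\sigma_{j+1}(\omega)$. We claim that $p=\omega/\rho$ and $y=Dv(p)$ satisfy
\begin{equation}\label{slope}
\begin{gathered}
|p|<N,\qquad Du(y)=p,\qquad u(y)\le h_j,\\
\omega\cdot y\ge\sigma_j(\omega)-2\rho h_j,\qquad\rho\,v(p)\le\sigma_j(\omega)+\rho h_j .
\end{gathered}
\end{equation}
Indeed, the Lipschitz bound gives $\sigma_j(\omega)-\sigma_{j+1}(\omega)\ge h_{j+1}|\omega|/N$, so $|p|<N$. Thus $u$ agrees near $y$ with the Legendre transform of $v$, and $y$ maximizes $\omega\cdot y-\rho u(y)$. The function $h\mapsto S_{\{u\le h\}}(\omega)$ is concave, so its slope is less than $\rho$ for $h\ge h_j$. Hence $u(y)\le h_j$. The last two inequalities follow from $u\ge-h_j$ and
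\[
\rho v(p)=\omega\cdot y-\rho u(y)\ge\sigma_j(\omega)-\rho h_j .
\]

\step{Step 3: Adapted bases.} In Step 4 we choose intervals $I_1\supset\dots\supset I_n$, where $I_k=[a_k,b_k]$ is $k$-flat. Once $I_k$ is known, we choose a vector $\xi_k$ as follows.

In a subspace $E$ for which $I_k$ is $k$-flat, take $y\in\partial D_{a_k}$ orthogonal to $\xi_1,\dots,\xi_{k-1}$. By \eqref{Z}, after a change of sign, $2C_0y\notin Z_{a_k}$. By separation there is $\xi_k$ with
\[
H_{a_k}(\xi_k)\le1,\qquad\xi_k\cdot y\ge1/(2C_0).
\]
The vector $y_k=3^{-n}y$ lies in $D_j$ for all $j\in I_k$.

The matrix $(\xi_l\cdot y_k)$ is triangular, with entries at most $1$ in absolute value and diagonal entries at least $c$. Consequently, for $j\in I_n$,
\begin{equation}\label{basis}
\Delta:=|\det(\xi_1,\dots,\xi_n)|\ge\frac c{|D_j|},\qquad\max_l|c_l|\le C_2\,H_j\Big(\sum_lc_l\xi_l\Big).
\end{equation}
The constant $C_2$ depends only on $n$ and $C_0$. Fix $\eta=1/(4n^2C_2)$.

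\step{Step 4: Selection of the intervals.} Along with $I_k$ we construct a number $\beta_k\in(0,1]$, a bounded random vector $\omega_k$, and a random number $\varrho_k\in(0,1]$ bounded away from zero. We require that
\[
m_k(\zeta,j)=\E\big[\sigma_j(\omega_k+\varrho_k\zeta)/\varrho_k\big]
\]
satisfy
\begin{equation}\label{ind}
m_k(\zeta,j)\ge m_k(0,a_k)-C\big(\beta_k+H_j(\zeta)\big)\qquad(\zeta\in\R^n,\ a_k\le j\le b_k+1).
\end{equation}
For $k=1$ this holds with $\omega_1=\xi_1$ and $\beta_1=\varrho_1=1$.

Assume \eqref{ind} for some $k<n$. Let $\Lambda=C+C/\eta$, with $C$ from \eqref{ind}, and put
\[
M(j)=\min_\zeta\big\{m_k(\zeta,j)+\Lambda H_j(\zeta)\big\},\qquad a_k\le j\le b_k+1 .
\]
The minimum exists because $H_j$ is lower semicontinuous and coercive. The function $M$ is non-increasing and is at most $m_k(0,a_k)$. By \eqref{ind}, its total decrease is at most $C\beta_k$, and every minimizer satisfies $H_j(\zeta)\le\eta\beta_k$.

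Take a family $(J_i)$ which attains $W_k(I_k)$, and assign weights with sum $1$ as follows.
\begin{itemize}
\item If $\gamma_k>0$, give $J_i$ the weight $(W_{k+1}(J_i)/W_k(I_k))^{1/\gamma_k}$.
\item If $\gamma_k=0$, keep a subfamily $G$ which attains $\|\cdot\|_0$, and give its members equal weights.
\item If $\gamma_k<0$, keep one interval which attains the maximum.
\end{itemize}
The intervals are disjoint. So one of them, $I_{k+1}$, with weight $w_{k+1}$, satisfies
\begin{equation}\label{pigeon}
M(a_{k+1})-M(b_{k+1}+1)\le Cw_{k+1}\beta_k .
\end{equation}
In the three cases we have, respectively,
\begin{equation}\label{ratio}
\frac{W_k(I_k)}{W_{k+1}(I_{k+1})}\ \le\ w_{k+1}^{-\gamma_k},\qquad\log_2(2/w_{k+1}),\qquad1 .
\end{equation}
Let $\zeta_k$ be a minimizer for $M(a_{k+1})$, and put $\omega_k'=\omega_k+\varrho_k\zeta_k$. For $a_{k+1}\le j\le b_{k+1}+1$ and all $\zeta$, \eqref{pigeon} gives
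\begin{equation}\label{shift}
\begin{aligned}
m_k(\zeta_k+\zeta,j)&\ge M(j)-\Lambda H_{a_{k+1}}(\zeta_k)-\Lambda H_j(\zeta)\\
&\ge m_k(\zeta_k,a_{k+1})-Cw_{k+1}\beta_k-\Lambda H_j(\zeta).
\end{aligned}
\end{equation}

We now introduce one new random variable, independent of the earlier ones.
\begin{itemize}
\item If $\gamma_k\ne0$, let $\tau_{k+1}$ be uniform on $[1,2]$, and put $\beta_{k+1}=w_{k+1}\beta_k$ and $\varrho_{k+1}=\varrho_k$.
\item If $\gamma_k=0$, all earlier exponents were negative, so $\beta_k=\varrho_k=1$. Let $\varrho_{k+1}$ take values in $[w_{k+1}/2,1]$, with $\log\varrho_{k+1}$ uniformly distributed. Put $\beta_{k+1}=\tau_{k+1}=1$.
\end{itemize}
In both cases define
\[
\omega_{k+1}=\omega_k'+\varrho_{k+1}\beta_{k+1}\tau_{k+1}\xi_{k+1}.
\]
For the same $j$ and all $\zeta$ we have
\begin{equation}\label{key}
\E\,\frac{\sigma_j(\omega_k'+\varrho_{k+1}\zeta)-\sigma_{a_{k+1}}(\omega_k')}{\varrho_{k+1}}\ge-C\big(\beta_{k+1}+H_j(\zeta)\big).
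\end{equation}
If $\gamma_k\ne0$, this is \eqref{shift}. If $\gamma_k=0$, condition on $\varrho_{k+1}$, apply \eqref{shift} to $\varrho_{k+1}\zeta$, and use $w_{k+1}\le2\varrho_{k+1}$.

Apply \eqref{key} to $\beta_{k+1}\tau_{k+1}\xi_{k+1}+\zeta$ and average over $\tau_{k+1}$. Since
\[
\sigma_{a_{k+1}}(\omega_{k+1})\le\sigma_{a_{k+1}}(\omega_k')+2\varrho_{k+1}\beta_{k+1},
\]
we obtain \eqref{ind} for $k+1$, with a larger constant. This completes the construction.

\step{Step 5: Localizing the gradient.} Choose $j\in I_n$ with $\delta_j=W_n(I_n)$. Write $\omega=\omega_n$ and $s_k=\varrho_k\beta_k$, so that $1=s_1\ge\dots\ge s_n$.

Call $q$ \emph{resonant} if it is an integer with $2\le q<n$. In that case $\beta_k=1$ for $k\le q$, $\varrho_k=1$ for $k<q$, and $\varrho_k=\varrho_q$ for $k\ge q$. Otherwise all $\varrho_k$ equal $1$. Collecting terms,
\begin{equation}\label{omega}
\omega=\tilde\xi_1+\sum_{k=2}^ns_k\tau_k\tilde\xi_k .
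\end{equation}
In the resonant case $\tilde\xi_1=\xi_1+\sum_{k<q}\zeta_k$ and $\tilde\xi_q=\xi_q+\sum_{k\ge q}\zeta_k$. In the other case $\tilde\xi_1=\xi_1+\sum_k\zeta_k$. All remaining $\tilde\xi_k$ equal $\xi_k$. By \eqref{basis} and the choice of $\eta$, the matrix which expresses $(\tilde\xi_k)$ in the basis $(\xi_k)$ is within distance $\frac12$ of the identity. Also $\sigma_j(\omega)\le H_j(\omega)\le C$.

Consider the random variables
\[
G_0=\frac{\sigma_j(\omega)-\sigma_{j+1}(\omega)}{s_n}\ge0,\qquad G_k=\frac{\sigma_j(\omega-s_k\xi_k)-\sigma_j(\omega)}{s_k}\ge-1\quad(1\le k\le n).
\]
We claim that all have expectation at most $C$. For $G_0$, use \eqref{ind} with $k=n$, $\zeta=0$ and the index $j+1$. If $k=1$, or if $q$ is resonant and $k<q$, then $s_k=1$ and $G_k\le H_j(\omega-\xi_k)\le C$. For the other $k$ we have $\varrho_k=\dots=\varrho_n$, so that $\omega=\omega_{k-1}'+\varrho_k(\beta_k\xi_k+\zeta)$ with
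\[
\zeta=\beta_k(\tau_k-1)\xi_k+\sum_{l>k}(\zeta_{l-1}+\beta_l\tau_l\xi_l).
\]
This $\zeta$ is independent of $(\omega'_{k-1},\varrho_k)$, and $H_j(\zeta)\le C\beta_k$. Hence $\sigma_j(\omega-s_k\xi_k)\le\sigma_{a_k}(\omega_{k-1}')+Cs_k$. Now \eqref{key}, with $k-1$ in place of $k$, gives $\E G_k\le C$.

By Markov's inequality there are a constant $C_3$ and an event $\mathcal E$, of probability at least $\frac12$, on which $G_0,\dots,G_n<C_3$. Let $P$ be the set of all points
\[
p=\omega/\rho,\qquad\rho=\mu\,C_3s_n/h_{j+1},\qquad1\le\mu\le2,
\]
which arise from outcomes in $\mathcal E$. For $p\in P$ and $y=Dv(p)$, \eqref{slope} applies. It gives $v(p)\le C/\rho$ and $\xi_k\cdot y\le\sigma_j(\xi_k)\le1$. It also gives
\[
-s_k\,\xi_k\cdot y\le\sigma_j(\omega-s_k\xi_k)-\omega\cdot y\le C_3s_k+8C_3s_n\le9C_3s_k .
\]
Therefore
\begin{equation}\label{box}
Dv(P)\subset\{y:\ u(y)\le h_j,\ |\tilde\xi_k\cdot y|\le C\text{ for all }k\}.
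\end{equation}

\step{Step 6: The volume estimate.} Define $z$ by $\tilde\xi_1\cdot z=1$ and $\tilde\xi_k\cdot z=0$ for $k\ge2$. On $P$ we have $p\cdot z=1/\rho$. Since $u$ is convex and $u\ge-h_j$, its total increase along any line parallel to $z$, within $\{u\le h_j\}$, is at most $2h_j$. By \eqref{ell}, \eqref{slope}, \eqref{box} and Fubini's theorem,
\begin{equation}\label{upper}
c\int_P\rho^{q-1}\,dp\le\int_P(p\cdot z)\det D^2v\,dp=\int_{Dv(P)}z\cdot Du\,dy\le\frac{Ch_j}\Delta .
\end{equation}

By \eqref{omega}, the coordinates of $p$ in the basis $(\tilde\xi_k)$ are $\rho^{-1}(1,s_2\tau_2,\dots,s_n\tau_n)$. Their logarithms are affine functions of the logarithms of $\mu$ and of the $n-1$ random variables, with Jacobian $\pm1$. Put $\ell=\log_2(2/w_q)$ in the resonant case, and $\ell=1$ otherwise. Changing variables,
\[
\int_P\rho^{q-1}\,dp\ge c\,\Delta\,\ell\ \E\Big[\mathbf 1_{\mathcal E}\,(h_j/s_n)^{n+1-q}\,s_2\cdots s_n\Big].
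\]
In the resonant case, $\varrho_q$ occurs in exactly $n+1-q$ of the factors $s_2,\dots,s_n$, and so it cancels. In both cases,
\[
\frac{s_2\cdots s_n}{s_n^{n+1-q}}=\frac{\beta_2\cdots\beta_n}{\beta_n^{n+1-q}}=\prod_{1\le k<n,\ \gamma_k>0}w_{k+1}^{-\gamma_k}.
\]
Combining this with \eqref{ratio}, \eqref{basis} and \eqref{upper}, we conclude that
\[
W_1(I_1)\le\delta_j\,\ell\prod_{\gamma_k>0}w_{k+1}^{-\gamma_k}\le C\,h_j^{n-q}\Delta^2\,\ell\prod_{\gamma_k>0}w_{k+1}^{-\gamma_k}\le C.\qedhere
\]
\end{proof}

\section{Long time existence and uniqueness}\label{sec:ex}

Theorems \ref{reg}, \ref{suff} and \ref{nec} prove Theorem \ref{point}. It remains to identify an arbitrary smooth solution with the generalized one. We use the usual dilation argument, as in \cite{CCD}. Proposition \ref{inf} confines it to a compact set.

\begin{proposition}[Uniqueness]\label{uniq}
If $\partial\cK_t'$, $0<t<T$, is a smooth solution with initial data $\Sigma_0$, then $T\le T_*$ and $\cK_t'=\cK_t$.
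\end{proposition}

\begin{proof}
Let $0<\lambda<1$. A convex hypersurface moving with speed $K^\alpha/\lambda$ cannot make a first contact from inside with a strictly convex solution of \eqref{flow}. Indeed, at the contact point it would have at least the same curvature, and so a strictly larger speed. For small $t$ we have $\cK^i_0\subset\inte\cK'_t$. Hence $\cK^i_{t/\lambda}\subset\cK'_t$ while both are defined, and so $\cK_t\subset\cK_t'$.

For the converse, put the origin in $\inte\cK_0$ and let $\cK^\lambda_t=\lambda\cK'_{t/\lambda^{2+n\alpha}}$. This family moves with speed $K^\alpha/\lambda$ and lies in $\lambda\cK_0$. If $\cK_0$ is compact, then $\cK^\lambda_t\subset\cK^i_t$ for large $i$. This also shows that $T\le T_*$.

Suppose that $\cK_0$ is non-compact, and fix $t_1<\lambda^{2+n\alpha}T$. The set $\lambda\cK_0$ has positive distance from $\Sigma_0$. By Proposition \ref{inf}, for large $R$ and then for large $i$,
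\[
\lambda\cK_0\cap\partial B_R\subset\inte\cK^i_{t_1},\qquad\lambda\cK_0\cap\overline{B_R}\subset\inte\cK^i_0 .
\]
A first contact in $\overline{B_R}$, up to time $t_1$, would therefore occur in the open ball at a positive time. This is impossible, so $\cK^\lambda_{t_1}\cap B_R\subset\cK_{t_1}$. Now let $R\to\infty$.

In both cases, letting $\lambda\to1$ gives $\cK'_t\subset\cK_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that a smooth solution exists. Its speed is positive, so Proposition \ref{uniq} gives $\cK_t\subset\inte\cK_0$ for $t>0$. By Proposition \ref{inf}, $\Sigma_0$ contains no line. By Theorem \ref{suff}, (a) or (b) holds.

Conversely, assume these conditions. By Theorem \ref{nec} no point waits. By Theorem \ref{reg}, the continuous family $\Sigma_t$, $0<t<T_*$, is then a smooth solution. It is unique by Proposition \ref{uniq}. The assertions about non-compact data follow from Proposition \ref{inf}.

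Finally, let $\cK_0$ be the epigraph of $u_0$ over $\Omega$. By \eqref{ray} with $e=e_{n+1}$, the set $\cK_t\subset\cK_0$ contains a vertical ray over each point of $\Omega$. So it is the epigraph of a finite convex function $u(\cdot,t)\ge u_0$ on $\Omega$. As $\Omega$ is open, no tangent hyperplane is vertical. Hence $u$ is smooth and solves \eqref{graph}. Each point of $\inte\cK_0$ lies in $\cK_t$ for small $t$, so $u(\cdot,t)\to u_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $K>0$ almost everywhere, $\Sigma_0$ contains no line. Suppose that $W(X)<\infty$ for some $X$, so that $|D_j|^2\ge ch_j^{n-q}$. As $0\le f\le h_j$ on $D_j$, the subgradients of $f$ on $\frac12D_j$ lie in $2h_j$ times the polar body of $D_j$. Hence
\[
\int_{\frac12D_j}\det D^2f\le\frac{Ch_j^n}{|D_j|}\le Ch_j^q\,|D_j| .
\]
So $K\le Ch_j^q$ over a subset of $\frac12D_j$ of measure at least $ch_j^{(n-q)/2}$. Since $(n\alpha-1)/2=(n-q)/(2q)$, it follows that
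\[
\int_{B_r\cap\{K\le Ch_j^q\}}K^{-(n\alpha-1)/2}\,dy\ge c\qquad\text{for all }j .
\]
This contradicts dominated convergence. Thus Theorem \ref{main} applies.

For sharpness, take $u_0=|x|^m$ on $\R^n$, with $m=2n/(n-q)$. Near the origin $K$ is comparable to $|x|^{n(m-2)}$. So $K^{-s}$ is locally integrable for every $s<1/(m-2)=(n\alpha-1)/2$. At the origin the $\delta_j$ are bounded, and flat intervals have bounded length. Hence $W(0)<\infty$, and there is no smooth solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} B.~Andrews, \emph{Motion of hypersurfaces by Gauss curvature}, Pacific J. Math. 195 (2000), 1--34.

\bibitem{CCD} B.~Choi, K.~Choi and P.~Daskalopoulos, \emph{Convergence of Gauss curvature flows to translating solitons}, arXiv:1901.01080.

\bibitem{CDKL} K.~Choi, P.~Daskalopoulos, L.~Kim and K.-A.~Lee, \emph{The evolution of complete non-compact graphs by powers of Gauss curvature}, arXiv:1603.04286.

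\bibitem{CEI} D.~Chopp, L.~C.~Evans and H.~Ishii, \emph{Waiting time effects for Gauss curvature flows}, Indiana Univ. Math. J. 48 (1999), 311--334.

\bibitem{C85} B.~Chow, \emph{Deforming convex hypersurfaces by the $n$th root of the Gaussian curvature}, J. Differential Geom. 22 (1985), 117--138.

\bibitem{C91} B.~Chow, \emph{On Harnack's inequality and entropy for the Gaussian curvature flow}, Comm. Pure Appl. Math. 44 (1991), 469--483.

\bibitem{DS} P.~Daskalopoulos and O.~Savin, \emph{$C^{1,\alpha}$ regularity of solutions to parabolic Monge--Amp\`ere equations}, Amer. J. Math. 134 (2012), 1051--1087.

\bibitem{F} W.~J.~Firey, \emph{Shapes of worn stones}, Mathematika 21 (1974), 1--11.

\bibitem{GH} C.~E.~Guti\'errez and Q.~Huang, \emph{A generalization of a theorem by Calabi to the parabolic Monge--Amp\`ere equation}, Indiana Univ. Math. J. 47 (1998), 1459--1480.

\bibitem{H} R.~S.~Hamilton, \emph{Worn stones with flat sides}, in: A tribute to Ilya Bakelman, Discourses Math. Appl. 3, Texas A\&M Univ., 1994, 69--78.

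\bibitem{K} N.~V.~Krylov, \emph{Nonlinear elliptic and parabolic equations of the second order}, Reidel, Dordrecht, 1987.

\bibitem{LL} G.~Li and Y.~Lv, \emph{Evolution of complete noncompact graphs by powers of curvature function}, arXiv:1901.04099.

\bibitem{PW} S.~Pan and Y.~Wei, \emph{Anisotropic Gauss curvature flow of complete non-compact graphs}, arXiv:2404.10298.

\bibitem{T} K.~Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. 38 (1985), 867--882.

\end{thebibliography}

\end{document}
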